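\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\px}{\partial_x}
\newcommand{\py}{\partial_y}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\spr}{\operatorname{spr}}

\title[A sharp uniqueness threshold]{A sharp uniqueness threshold for the 2D anisotropic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Weak solutions of the two-dimensional Navier--Stokes equations with viscosity in one direction are known to satisfy the energy equality. We show that they are nevertheless not unique, and we find the Sobolev exponent at which uniqueness breaks down. For every $\sigma<1/2$, some bounded datum in $H^\sigma$ gives rise to a continuum of weak solutions, with no external force. If the datum has more than half a derivative in the inviscid direction, there is exactly one global weak solution. We also prove global existence for all bounded data of finite energy. The counterexample is a stack of thin oscillating layers, each of which amplifies the vertical velocity it receives from below.
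\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Cauchy problem for
\begin{equation}\label{ans}
\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=\px^2u,\qquad\operatorname{div}u=0,
\end{equation}
with velocity $u=(u_1,u_2)$, pressure $p$ and $(x,y)\in\R^2$. Viscosity acts only horizontally, as in models of geophysical flows \cite{CDGG}. The energy controls $\px u$ and $\py u_2=-\px u_1$, but not $\py u_1$.

\begin{defn}\label{weak}
A weak solution on $(0,T)$ is a solenoidal field $u\in L^\infty(0,T;L^2)$ with $\px u\in L^2(0,T;L^2)$ that satisfies \eqref{ans} when tested with solenoidal fields in $C_c^\infty((0,T)\times\R^2)$.
\end{defn}

Demmel and Wiedemann \cite{DW} proved that every weak solution lies in $C([0,T];L^2)$ and obeys
\begin{equation}\label{energy}
\|u(t)\|_{L^2}^2+2\int_0^t\|\px u\|_{L^2}^2\,ds=\|u(0)\|_{L^2}^2 .
\end{equation}
They deduced weak-strong uniqueness when one solution has $\py u_1\in L^2_tL^2$, and pointed out that existence and uniqueness for $L^2$ data are open. Later work treats the half-plane \cite{TW}, an Onsager-type criterion \cite{Liang} and energy equality in three dimensions \cite{YWW}. The weakest assumption under which we know \eqref{ans} to have been solved remains $u_0,\py u_0\in L^2$, due to Liang, Zhang and Zhu \cite{LZZ}; see also \cite{CG}.

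Our main result answers the uniqueness question in the negative.

\begin{thm}[Non-uniqueness]\label{thm-non}
Let $0\le\sigma<1/2$ and $T>0$. There is a solenoidal $u_0\in H^\sigma(\R^2)\cap L^\infty(\R^2)$, with arbitrarily small $H^\sigma$ norm, that is the initial value of a continuum of distinct weak solutions on $(0,T)$.
\end{thm}

All these solutions satisfy \eqref{energy}, and each is a strong $L^2$ limit of smooth solutions. The exponent $1/2$ cannot be raised. Let $H^{0,\sigma}$ be the space with norm $\|\langle\py\rangle^\sigma f\|_{L^2}$, so that $H^\sigma\subset H^{0,\sigma}$ for $\sigma\ge0$.

\begin{thm}[Uniqueness]\label{thm-uni}
Let $1/2<\sigma<1$ and let $u_0\in H^{0,\sigma}$ be solenoidal. For every $T>0$, there is exactly one weak solution on $(0,T)$ with $u(0)=u_0$. It satisfies
\begin{equation}\label{reg}
u\in L^\infty(0,T;H^{0,\sigma}),\qquad\px u\in L^2(0,T;H^{0,\sigma}).
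\end{equation}
\end{thm}

Here the data may be large, and uniqueness holds in the whole class of Definition \ref{weak}. In three dimensions, local existence in $H^{0,\sigma}$ with $\sigma>1/2$ is due to Chemin, Desjardins, Gallagher and Grenier \cite{CDGG}, uniqueness among solutions with \eqref{reg} to Iftimie \cite{If}, and norm inflation in $H^{1/2}$ to Feng, Wang and Wu \cite{FWW}. Both theorems above use the following existence result, which requires no derivative of the datum.

\begin{thm}[Existence]\label{thm-ex}
Let $u_0\in L^2\cap L^\infty$ be solenoidal. For every $T>0$, there is a weak solution on $(0,T)$ with $u(0)=u_0$ and
\begin{equation}\label{Lr}
\sup_{t\le T}\|u_1(t)\|_{L^r}^2\le Cr\log r\quad\text{for all }r\ge4 .
\end{equation}
\end{thm}

We do not decide uniqueness at the endpoint $\sigma=1/2$, nor existence for arbitrary $L^2$ data.

\subsection{Proof strategy}
For Theorem \ref{thm-ex}, the only possible defect in a limit of smooth solutions is that of $u_1^2$. We prove \eqref{Lr} by adapting an estimate of Cao and Wu \cite{CW} to data without derivatives. An Osgood argument in the manner of Yudovich \cite{Yu} then removes the defect.

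For Theorem \ref{thm-uni}, we subtract the energy balance of a mollified solution \cite{CET} from \eqref{energy}. This shows that every weak solution inherits the regularity of its datum for a short time. Iftimie's method of estimating differences in $H^{0,-1/2}$ then applies.

Theorem \ref{thm-non} rests on the following mechanism. A small vertical velocity $\eta(t,x)$ tilts a thin layer in which $u_1$ oscillates rapidly in $y$. The tilt changes the rate at which horizontal viscosity damps the oscillation, and so changes the mean of $u_1^2$. By incompressibility, the vertical velocity above the layer changes as well. The result is a linear transfer operator $\cM$, and a Phragm\'en--Lindel\"of argument shows that its spectral radius can be prescribed. We stack rescaled layers that accumulate at $y=0$. A perturbation introduced below the $m$-th layer tends to zero as $m\to\infty$, yet has a fixed size when it reaches the top.

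Deriving non-uniqueness from a scale-invariant instability goes back to Jia and \v Sver\'ak \cite{JS}, Vishik \cite{Vi} and Albritton, Bru\'e and Colombo \cite{ABC}. Data with infinitely many scales, each acting on the next, appear in \cite{Pa,CP}; see also the cascade construction \cite{HQSZ} in three dimensions. To our knowledge, the instability used here is new.

\section{Preliminaries}
We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_r$ for the $L^r$ norm. The one-dimensional inequality $\|g\|_\infty^2\le\|g\|\|g'\|$ gives
\begin{equation}\label{agmon}
\begin{gathered}
\|fg\|^2\lesssim\|f\|\|\px f\|\|g\|\|\py g\|,\qquad\|g\|_{L^\infty_yL^2_x}^2\lesssim\|g\|\|\py g\|,\\
\|f\|_{L^4_xL^2_y}^2+\|f^2\|_{L^1_yL^2_x}\lesssim\|f\|^{3/2}\|\px f\|^{1/2}.
\end{gathered}
\end{equation}
The pressure is $p=\Pi(u,u)$, where $\Pi(a,b)=\sum R_iR_j(a_ib_j)$ and $R_i$ are the Riesz transforms. For solenoidal $a,b$,
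\begin{equation}\label{press}
\|\Pi(a,a)\|\lesssim\|a\|\|\px a\|,\qquad\|\nabla\Pi(a,b)\|\lesssim\big\||a||\px b|+|b||\px a|\big\|.
\end{equation}
The first bound is \cite[Lemmas 2.1 and 3.1]{DW}. The second follows from $\partial_kR_i=R_k\partial_i$ and $\py a_2=-\px a_1$. We also use that weak solutions satisfy $\partial_tu\in L^2_tH^{-1}$ \cite[Proposition 3.2]{DW}.

Solenoidal data in $H^\infty$ have unique global solutions in $H^\infty$, which we call \emph{smooth}. Since the vorticity obeys the maximum principle, the proof for the Euler equations \cite[Chapter 3]{MB} applies.

Fix an even mollifier $0\le\phi\in C_c^\infty(-1,1)$, and let $u_\delta$ be the mollification of $u$ in $y$ at scale $\delta$. Put $Du=u(x,y-h)-u(x,y-h')$. Testing \eqref{ans} with $(u_\delta)_\delta\in L^2_tH^1$ gives
\begin{equation}\label{moll}
\frac12\frac d{dt}\|u_\delta\|^2+\|\px u_\delta\|^2=\Phi_\delta,
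\end{equation}
where $\Phi_\delta=\int[(u\otimes u)_\delta-u_\delta\otimes u_\delta]:\nabla u_\delta$. Thus $2\Phi_\delta$ is the average, with respect to $\phi_\delta(h)\phi_\delta(h')\,dh\,dh'$, of
\begin{equation}\label{flux}
\int\big[(Du_1)^2-(Du_2)^2\big]\px u_{1,\delta}+\int Du_1Du_2\,\px u_{2,\delta}+\int Du_1Du_2\,\py u_{1,\delta}.
\end{equation}

\section{Existence for bounded data}
\begin{lem}\label{apriori}
Let $u$ be a smooth solution with $\|u(0)\|+\|u(0)\|_\infty\le M$. Then $u$ is bounded in $L^\infty(0,T;L^5)$, $p$ is bounded in $L^2(0,T;H^1)$, and \eqref{Lr} holds. All constants depend only on $M$ and $T$.
\end{lem}
\begin{proof}
Put $\mathcal D=\||u||\px u|\|$, so that $\|\nabla p\|\lesssim\mathcal D$, and test \eqref{ans} with $|u|^2u$. We integrate the term with $\px p$ by parts. By Ladyzhenskaya's inequality, \eqref{agmon} and \eqref{press},
\[
\Big|\int|u|^2u\cdot\nabla p\Big|\lesssim\|p\|_4\|u\|_4\mathcal D+\mathcal D\,\||u|^2u_2\|\lesssim(\|u\|\|\px u\|)^{1/2}\|u\|_4\mathcal D^{3/2}.
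\]
Hence $\frac d{dt}\|u\|_4^4+\mathcal D^2\lesssim\|u\|^2\|\px u\|^2\|u\|_4^4$. This bounds $u$ in $L^\infty_tL^4$, $\mathcal D$ in $L^2_t$ and $p$ in $L^2_tH^1$.

For $r\ge4$ and $f=|u_1|^{r/2}$, testing the first equation with $|u_1|^{r-2}u_1$ yields
\begin{equation}\label{rineq}
\frac d{dt}\|f\|^2+\|\px f\|^2\le r^2\int p^2|u_1|^{r-2}.
\end{equation}
Taking $r=5$ bounds $\|u_1\|_5$. Moreover, $\frac d{dt}\|u_2\|_5^5\lesssim\|\nabla p\|\|u_2^2\|_4^2\lesssim\mathcal D^2\|u\|_4^2$. So $\|u\|_5$ and $\|p\|_{5/2}$ are bounded.

Now split $p=p^\flat+p^\sharp$ smoothly at frequency $r^{20}$. Then $\|p^\flat\|_r^2\lesssim\log r\,\|p\|_{H^1}^2$ and $r\|p^\sharp\|\lesssim\|\nabla p\|$. For the dyadic block at frequency $\lambda$, Bernstein's inequality gives
\[
\|p_\lambda\|_{L^4_xL^\infty_y}\lesssim\min\{\lambda^{-1/4}\|\nabla p\|,\ \lambda^{11/20}\|p\|_{5/2}\}\lesssim\lambda^{-1/20}\|\nabla p\|^{3/4}.
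\]
By \eqref{agmon}, it follows that $r^2\int(p^\sharp)^2f^2\lesssim\|\nabla p\|^{3/2}\|f\|^{3/2}\|\px f\|^{1/2}$. We insert this into \eqref{rineq}, using $|u_1|^{r-2}\le1+f^2$ in the term with $p^\sharp$. For $Z=(1+\|u_1\|_r^r)^{2/r}$ we obtain $Z'\lesssim\|p\|_{H^1}^2(r\log r+Z)$, and \eqref{Lr} follows.
\end{proof}

\begin{prop}\label{compact}
Let $u^n$ be smooth solutions whose data are bounded in $L^\infty$ and converge to $u_0$ in $L^2$. Along a subsequence, $u^n(t)\to u(t)$ in $L^2$ for every $t\in[0,T]$, where $u$ is a weak solution with $u(0)=u_0$ and \eqref{Lr}.
\end{prop}
\begin{proof}
Along a subsequence, $u^n(t)\rightharpoonup u(t)$ for every $t$, and $u_2^n\to u_2$ in $L^2_{loc}$ by the Aubin--Lions lemma. Put $z^n=u^n-u$. By Lemma \ref{apriori}, $u$ satisfies \eqref{Lr}, and we may assume that $(z_1^n)^2\rightharpoonup\nu$ in $L^2_tL^2$. Then $u$ solves \eqref{ans} with the additional force $-(\px\nu,0)$.

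Since $\|Du_2\|\le2\delta\|\px u\|$, the expression \eqref{flux} is bounded by
\[
C\|\px u\|\sup_{|h|\le2\delta}\|u(x,y+h)-u(x,y)\|_4^2,
\]
which tends to zero in $L^1_t$. So $u$ satisfies \eqref{energy} with $2\int_0^t\!\int\nu\,\px u_1$ added on the right. Subtracting this from \eqref{energy} for $u^n$ gives
\begin{align*}
\|z^n(t)\|^2+2\int_0^t\|\px z^n\|^2&=-2\int_0^t\!\!\int(z_1^n)^2\px u_1+o(1)\\
&\le2\int_0^t\|\px z^n\|^2+2\int_0^t\!\!\int u_1^2(z_1^n)^2+o(1).
\end{align*}
For $r\ge2$ we have $\int u_1^2(z_1^n)^2\le\|u_1\|_{2r}^2\|z^n\|^{2-4/r}\|z^n\|_4^{4/r}$. Let $N(t)=\limsup_n\|z^n(t)\|^2$ and $A=e^4(1+\sup N)$. Fatou's lemma and the choice $r=\log(A/N(s))$ at time $s$ yield
\[
N(t)\lesssim\int_0^tN\log(A/N)\log\log(A/N)\,ds .
\]
By Osgood's lemma, $N=0$. Hence $\nu=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ex}]
Apply Proposition \ref{compact} to mollified data.
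\end{proof}

\section{Uniqueness above the threshold}
Fix $1/2<\sigma<1$, and call a weak solution \emph{regular} on an interval if it satisfies \eqref{reg} there. Put
\[
e_\delta=\|u\|^2-\|u_\delta\|^2,\qquad X_J=\|u\|^2+\sum_{j=0}^J4^{j\sigma}e_{2^{-j}},
\]
and define $d_\delta$ and $D_J$ in the same way from $\px u$. If $\zeta$ is the vertical frequency, the Fourier weight of $e_\delta$ is comparable to $\min\{1,\delta^2\zeta^2\}$. That of $X_J$ is comparable to $\min\{\langle\zeta\rangle,2^J\}^{2\sigma}$, uniformly in $J$.

\begin{lem}\label{inherit}
Every weak solution satisfies
\begin{equation}\label{XJ}
X_J'+D_J\le C\Big(\min\big\{\|u_1\|_\infty^2,(X_JD_J)^{1/2}\big\}+\|\px u\|^2\Big)X_J .
\end{equation}
If $u(0)\in H^{0,\sigma}$, then $u$ is regular on an interval $(0,T_1)$. The time $T_1$ and the bounds depend only on $\|u(0)\|_{H^{0,\sigma}}$.
\end{lem}
\begin{proof}
By \eqref{energy} and \eqref{moll}, $\frac12e_\delta'+d_\delta=-\Phi_\delta$. We have $\|Du\|^2+\delta^2\|\py u_\delta\|^2\lesssim e_\delta$, and likewise for $\px u$. Let $m_\delta$ be the supremum of $\delta^{-1}|\int_Iu_1\,dy|$ over all $x$ and all intervals $I$ of length at most $2\delta$. Then $\|u_{1,\delta}\|_\infty\lesssim m_\delta$.

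In the first integral of \eqref{flux}, we integrate by parts in $x$. In the second, we use \eqref{agmon}. In the third, we write $Du_2=\px\int_{y-h}^{y-h'}u_1$ and integrate by parts in $x$. This gives
\[
|\Phi_\delta|\lesssim(m_\delta+\|\px u\|)(e_\delta d_\delta)^{1/2},\qquad\text{so}\qquad e_\delta'+d_\delta\lesssim(m_\delta^2+\|\px u\|^2)e_\delta .
\]
Clearly $m_\delta\le2\|u_1\|_\infty$. Since $\sigma>1/2$, the integral
\[
\int\min\{1,(\delta\zeta)^{-2}\}\min\{\langle\zeta\rangle,\delta^{-1}\}^{-2\sigma}\,d\zeta
\]
is bounded uniformly in $\delta\le1$. Cauchy--Schwarz in $\zeta$ and the Sobolev inequality in $x$ therefore give $m_{2^{-j}}^2\lesssim(X_JD_J)^{1/2}$ for $j\le J$. Summing over $j$ proves \eqref{XJ}. In particular, $X_J'+\frac12D_J\lesssim X_J^3+\|\px u\|^2X_J$ uniformly in $J$, which gives the last assertion.
\end{proof}

\begin{lem}\label{iftimie}
Two regular solutions $u,v$ with the same datum coincide.
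\end{lem}
\begin{proof}
Put $w=u-v$ and $\Lambda=\langle\py\rangle$. We test the equation for $w$, whose nonlinearity is $u\cdot\nabla w+w\cdot\nabla v$, with the solenoidal field $\varphi=\Lambda^{-1}w\in L^2_tH^1$. For fixed $(t,x)$, let $|\cdot|_s$ be the $H^s$ norm in $y$. Incompressibility gives $|w_2|_{1/2}\le|w|_{-1/2}+|\px w|_{-1/2}$. By Lemma \ref{product},
\begin{align*}
\Big|\int u_1\px w\cdot\varphi\,dy\Big|+\Big|\int w_2\py v\cdot\varphi\,dy\Big|&\lesssim(|u|_\sigma+|v|_\sigma)(|w|_{-1/2}+|\px w|_{-1/2})|w|_{-1/2},\\
\Big|\int w_1\px v\cdot\varphi\,dy\Big|&\lesssim|\px v|_\sigma|w|_{-1/2}^2 .
\end{align*}
Since $\py\Lambda$ is skew-adjoint, $\int u_2\py w\cdot\varphi\,dy=\frac12\int[u_2,\py\Lambda]\varphi\cdot\varphi\,dy$. The Fourier kernel of this commutator is bounded by $C|\widehat{\py u_2}(\zeta-\zeta')|(\langle\zeta\rangle+\langle\zeta'\rangle)$. Lemma \ref{product}, applied to the moduli of the Fourier transforms, bounds the term by $C|\px u|_\sigma|w|_{-1/2}^2$.

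Let $A=\|u\|_{H^{0,\sigma}}+\|v\|_{H^{0,\sigma}}$, and define $B$ likewise from $\px u,\px v$. We integrate in $x$ and use the Sobolev inequality in $x$ and Young's inequality. The result is
\[
\frac d{dt}\|w\|_{H^{0,-1/2}}^2\lesssim(1+AB+B^{4/3})\|w\|_{H^{0,-1/2}}^2 .
\]
Gr\"onwall's lemma gives $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-uni}]
Lemma \ref{inherit} for mollified data and the Aubin--Lions lemma yield a regular solution on $(0,T_1)$. Let $X=e^4+X_\infty$ and $D=D_\infty$. For $0<\alpha<\sigma-1/2$ we have $\|u\|_{C^\alpha}^2\lesssim X+D$. Hence $u(t_0)\in L^\infty$ for some $t_0<T_1$, and we continue $u$ from $t_0$ by Theorem \ref{thm-ex}.

Averaging over a disc of radius $\rho$ gives $\|u_1\|_\infty\lesssim\rho^{-2/r}\|u_1\|_r+\rho^\alpha(X+D)^{1/2}$. Choose $\rho=(X+D)^{-1/(2\alpha)}$ and $r=\log(X+D)$. By \eqref{Lr}, $\|u_1\|_\infty^2\lesssim\lambda(X+D)$ for $t>t_0$, where $\lambda(s)=\log s\log\log s$. We let $J\to\infty$ in \eqref{XJ} and distinguish $D\le X^2$ from $D>X^2$. As long as $u$ is regular, this gives, in integrated form,
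\[
X'+\tfrac12D\lesssim\big(\lambda(X)+\|\px u\|^2\big)X .
\]
So $X$ stays bounded, and by Lemma \ref{inherit}, $u$ is regular on $(0,T)$. If another weak solution agrees with $u$ at some time, then by Lemmas \ref{inherit} and \ref{iftimie} it agrees with $u$ a little longer. Continuity in $L^2$ finishes the proof.
\end{proof}

\section{The transfer operator}
In this section, functions depend on $(t,x)$ only. Put $Hg(t)=\int_0^te^{(t-s)\px^2}g(s)\,ds$, and let $|g|_t$ be the norm of $L^2((0,t)\times\R)$. We use the standard bounds
\begin{equation}\label{heat}
\begin{gathered}
|\px^2Hg|_t\le|g|_t,\qquad|\px Hg|_t\le\|g\|_{L^1(0,t;L^2)},\\
\|\px e^{t\px^2}\|_{L^2\to L^2}\lesssim t^{-1/2},\qquad\|e^{t\px^2}\|_{L^1\to L^2}\lesssim t^{-1/4}.
\end{gathered}
\end{equation}
Let $Y$ be the Hilbert space with norm
\[
\|g\|_Y^2=\int_0^\infty\|g(t)\|^2(1+t)^{-4}\,dt=4\int_0^\infty|g|_t^2(1+t)^{-5}\,dt .
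\]
Let $\mathcal A$ be the space of functions $F(x)$ with $\widehat F\in C_c^\infty(\{\frac14<|\xi|<2\})$. We also write $F$ for the caloric extension $e^{t\px^2}F$, which obeys $\|F(t)\|_\infty\le\|\widehat F\|_1e^{-t/16}$. Fix $\gamma\ge8$. For $F,G\in\mathcal A$, define
\[
\cT\eta=\px^2H\big[F\,H(G\eta)-G\,H(F\eta)\big],\qquad S\eta(t,x)=2^{-\gamma}\eta(4t,2x),\qquad\cM=e^{\cT}S .
\]
Note that $\|S\|_{Y\to Y}\le2^{3-\gamma}<1/4$. The spectral radius on $Y$ is denoted by $\spr$.

\begin{prop}\label{amplifier}
Let $\varrho>1$. There are real $F,G\in\mathcal A$ such that $\cT$ is compact and $\spr\cM=\varrho$. Moreover, there are $\tau_0>0$, $c>0$ and a real $\psi\in C_c^\infty(\R)$ such that
\[
\eta_*=\mathbf 1_{t>\tau_0}\,e^{(t-\tau_0)\px^2}\psi'
\]
satisfies $\|\cM^j\eta_*\|_Y\ge c\varrho^j$ for all $j\ge0$.
\end{prop}
\begin{proof}
\emph{Step 1: compactness and an upper bound.} The map $\eta\mapsto H(G\eta)$ is bounded from $Y$ to $L^\infty_tL^2_x\cap H^1_{loc}$, and $F$ decays rapidly in $t$ and $x$. So $\cT$ is compact by Rellich's theorem, and $\cM-S$ is compact. With $a=\|\widehat F\|_1\|\widehat G\|_1$, \eqref{heat} gives
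\[
|\cT\eta|_t^2\le4a^2\int_0^tse^{-s/8}|\eta|_s^2\,ds .
\]
We iterate, starting from $|\eta|_s\le(1+s)^2\|\eta\|_Y$, and find $\|\cT^j\|\le(Ca)^j/\sqrt{j!}$. Therefore
\begin{equation}\label{order}
\log\spr\cM\le Ca^{2/3}.
\end{equation}

\emph{Step 2: large spectral radius for complex profiles.} Choose nonzero $F_0,G$ with $\widehat{F_0},\widehat G\ge0$ supported in $(-0.7,-0.5)$ and $(-1,-0.8)$, respectively. Let $F=-KF_0$ with $K>0$. Consider frequencies $\kappa_1$ of $F$ and $\kappa_2$ of $G$. The bracket in $\cT$ sends the frequency $\xi$ at time $s$ to the frequency $\xi+\kappa_1+\kappa_2$ at time $t>s$. Up to a positive constant, the kernel is
\[
\widehat F(\kappa_1)\widehat G(\kappa_2)\,e^{-(\kappa_1^2+\kappa_2^2)t-\xi^2(t-s)}\big(e^{-2\xi\kappa_2(t-s)}-e^{-2\xi\kappa_1(t-s)}\big).
\]
The last factor is positive for $\xi>0$, and positive output frequencies come only from positive input frequencies. The minus signs in $F$ and in the symbol of $\px^2$ cancel. Hence $\cT$ and $S$ preserve the relation $\eta\succeq0$, by which we mean that $\widehat\eta(t,\xi)\ge0$ for $\xi>0$.

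Let $\widehat{\eta_0}$ be the indicator function of $[1,4]\times[1,2]$. Then $\widehat{S\eta_0}$ is a positive multiple of the indicator function of $[\frac14,1]\times[2,4]$. Since $-1.7<\kappa_1+\kappa_2<-1.3$, we get $\cM\eta_0\succeq\cT S\eta_0\succeq cK\eta_0$, with $c>0$ independent of $K$. Iterating gives $\spr\cM\ge cK$.

\emph{Step 3: real profiles.} Suppose that $\spr\cM\le\varrho$ for all real $F,G\in\mathcal A$. For real $F_1,F_2,G$ and $F=F_1+zF_2$, the operator $\cM$ is entire in $z$. By \eqref{order} and Lemma \ref{spectral}(i), the bound $\spr\cM\le\varrho$ extends from real to complex $z$. It therefore holds for all complex $F\in\mathcal A$. The same argument in $G$ extends it to all complex pairs, which contradicts Step 2. So $\spr\cM>\varrho$ for some real pair. We replace $F$ by $sF$ with $0\le s\le1$. By Lemma \ref{spectral}(ii), some $s$ gives $\spr\cM=\varrho$.

\emph{Step 4: the seed.} By Lemma \ref{spectral}(ii), there is a functional $0\ne\Gamma\in Y^*$ with $\Gamma\cM=\lambda\Gamma$ and $|\lambda|=\varrho$. Functions of the form $\eta_*$ span a dense subspace of $Y$. Indeed, derivatives of test functions are dense in $L^2(\R)$, and every $\eta\in C_c^\infty((0,\infty)\times\R)$ equals $H(\partial_t-\px^2)\eta$. So $\Gamma\eta_*\neq0$ for one of them, and the lower bound follows.
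\end{proof}

\section{Non-uniqueness below the threshold}
Given $\sigma<1/2$, fix $\gamma\ge8$ with $\gamma/(2\gamma+4)>\sigma$. Apply Proposition \ref{amplifier} with $q<\varrho<q^2$, where $q=2^{1/20}$, and put $f=F+iG$. Fix the following smooth real functions:
\begin{itemize}
\item an even $\chi$ supported in $(-1,1)$, equal to $1$ on $[-\frac12,\frac12]$;
\item $\theta$ supported in $(\frac12,1)$, with $\int\theta^2=1$;
\item an odd $\beta$, equal to $1$ on $[1,\infty)$.
\end{itemize}
Constants may depend on these choices, but not on the parameters $k_0,k,m,\mu,T'$ below.

\subsection{The layers}
Set
\[
\ell_k=2^{-k},\qquad t_k=\ell_k^2,\qquad h_k=\ell_k^\gamma,\qquad\eps_k=q^{-k}=t_k^{1/40},\qquad L_k=\eps_k^{-2}=\ell_k^{-1/10}.
\]
In \emph{level-$k$ variables}, we measure $t,x,y$ and $u_2$ in units of $t_k,\ell_k,h_k$ and $h_k$, leave $u_1$ and $p$ unscaled, and drop the index $k$. Then
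\begin{equation}\label{scaled}
\px u_1+\ell\,\py u_2=0,\qquad(\partial_t-\px^2)u_1=-\ell\,\px(u_1^2+p)-\ell^2\py(u_1u_2).
\end{equation}
Let $k\ge k_0$, with $k_0$ large. Put $\omega_0=\ell^{-2}$ and $\omega_j=\ell^{-2}L^{-3}(2L+j)$ for $0<|j|<L$. For $y>0$, the $k$-th layer is
\[
U^k=(\py\Psi,-\ell^{-1}\px\Psi),\qquad\Psi=\theta(y)\operatorname{Re}\sum_{|j|<L}\chi(j/L)f(t,x-j)\frac{e^{i\omega_jy}}{i\omega_j}.
\]
The wave $j=0$ is the amplifier. The slower waves $j\ne0$ make the mean of $(U_1^k)^2$ nearly constant in $x$, so that the layer produces almost no vertical velocity by itself. Since $f$ and its derivatives are $O(e^{-ct}(1+x^2)^{-1})$, we have for $0\le n\le3$
\begin{equation}\label{Uk}
|\px^nU_1^k|+\ell^{-4/5}|\px^nU_2^k|+\ell^2|\py U_1^k|\lesssim e^{-ct}.
\end{equation}
The $L^2_x$ norms obey the same bounds with an additional factor $L^{1/2}$.

We return to the original variables and extend $U_1^k$ evenly and $U_2^k$ oddly in $y$. The fields $U^k$ are solenoidal, solve $\partial_tU^k=\px^2U^k$, and are supported in the disjoint sets $\Sigma_k=\{h_k/2<|y|<h_k\}$. Our datum is
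\[
u_0=\sum_{k\ge k_0}U^k(0).
\]
It is bounded. Interpolation between $L^2$ and $H^1$ gives $\|U^k(0)\|_{H^\sigma}\lesssim\ell_k^{\gamma/2-\sigma(\gamma+2)}$, so $\|u_0\|_{H^\sigma}\to0$ as $k_0\to\infty$.

For $m\ge k_0$, let $U=\sum_{k=k_0}^mU^k$ and $P=\Pi(U,U)$. By \eqref{Uk}, \eqref{press} and $\gamma\ge8$, for $t\le1$,
\begin{equation}\label{U}
\begin{gathered}
\|U\|_\infty+\|U\|+\|U\cdot\nabla U\|+\|P\|_{H^1}+\|\px^2P\|_{H^1}\lesssim1,\\
\|\px U\|_\infty+\|U\cdot\nabla U_1\|_{L^\infty_yL^2_x}\lesssim t^{-1/2},\qquad|\py U_1|\lesssim\frac{e^{-ct/t_k}}{h_kt_k}\ \text{ on }\Sigma_k .
\end{gathered}
\end{equation}
For $|\mu|\le1$, let $u=U+w$ be the smooth solution that starts at time $\tau=\tau_0t_{m+1}$ from
\[
w(\tau)=(-\py\varphi,\px\varphi),\qquad\varphi=\mu\,h_{m+1}\ell_{m+1}\,\psi(x/\ell_{m+1})\,\beta(y/h_{m+1})\,\chi(y/2).
\]
Then $u_1$ stays even and $u_2$ stays odd in $y$. We have $\|w(\tau)\|\lesssim\tau$, and $u(\tau)$ is bounded in $L^2\cap L^\infty$.

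From now on we work on a time interval $(\tau,T')$ with $T'\le1$. Functions are set to zero outside it before $H$ is applied or a norm is taken. Since $\cT$ and $S$ are causal, their bounds survive this truncation. Let $I=(\frac12,1)$, and let $z_k$ be $w_2$ in level-$k$ variables, restricted to $y\in I$. Our bootstrap hypothesis is
\begin{equation}\label{boot}
\|z_k\|_{L^2(I;Y)}\le\eps_k\qquad\text{for }k_0\le k\le m .
\end{equation}

\subsection{Energy and pressure}
Put $b=1/40$, $Q_k=\{|y|<h_k\}$ and
\[
E(t)=\max_{0\le k\le m+1}\frac1{h_k}\Big(\sup_{s\le t}\|w_1(s)\|_{L^2(Q_k)}^2+\int_\tau^t\|\px w_1\|_{L^2(Q_k)}^2\,ds\Big).
\]
\begin{lem}\label{local}
There is $T_0\in(0,1]$ such that, if $T'\le T_0$ and \eqref{boot} holds, then for $\tau\le t\le T'$,
\[
E(t)\lesssim t^{1/2+2b},\qquad\|p\|_{L^2(\tau,t;L^\infty_yL^2_x)}\lesssim t^{1/2},\qquad\sup_y|\px^2Hp|_t\lesssim t .
\]
\end{lem}
\begin{proof}
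By \eqref{boot}, the $L^2$ norm of $(1+s/t_k)^{-2}w_2$ on $(\tau,T')\times\Sigma_k$ is at most $Ch_k^{3/2}t_k^{3/4+b}$. With \eqref{U} and Cauchy--Schwarz in time,
\begin{equation}\label{input}
\int_\tau^t\|w_2\py U_1\|_{L^2(\Sigma_k)}\,ds\lesssim h_k^{1/2}\min\{t,t_k\}^{1/2}t_k^{b-1/4}\le h_k^{1/2}t^{1/4+b}.
\end{equation}

\emph{Step 1: the total energy.} We have
\[
\frac12\frac d{ds}\|w\|^2+\|\px w\|^2\lesssim s^{-1/2}\|w\|^2+\big(1+\|w_2\py U_1\|\big)\|w\| .
\]
Fix $t$. On the layers with $t_k\ge t^{1/2}$ we have $|\py U_1|\lesssim t^{-1/2}/|y|$. By Hardy's inequality, their contribution to $\|w_2\py U_1\|$ is at most $Ct^{-1/2}\|\px w\|$. For the other layers, the sum of \eqref{input} is at most $Ct^{\gamma/8}\le Ct$. Young's inequality and Gr\"onwall's lemma on $(\tau,t)$ give
\begin{equation}\label{global}
\|w(t)\|+\|\px w\|_{L^2(\tau,t;L^2)}\lesssim t .
\end{equation}

\emph{Step 2: the pressure.} Write $p=P+\pi_1+\pi_2$, with $\pi_1=2\Pi(U,w)$ and $\pi_2=\Pi(w,w)$. By \eqref{press}, \eqref{U} and \eqref{global}, $\|\pi_1\|_{L^2(\tau,t;H^1)}\lesssim t$ and $\|\pi_2\|_{L^2(\tau,t;L^2)}\lesssim t^2$. Lemma \ref{apriori} bounds $\nabla p$, and hence $\nabla\pi_2$, in $L^2_tL^2$. So \eqref{agmon} gives
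\[
\|\pi_1+\pi_2\|_{L^2(\tau,t;L^\infty_yL^2_x)}\lesssim t .
\]
Both pressure bounds now follow from \eqref{U} and \eqref{heat}.

\emph{Step 3: the energy in a strip.} The term $k=0$ of $E$ is $O(t^2)$ by \eqref{global}, and $E(\tau)\lesssim\tau^{3/2}$. For $k\ge1$, we test
\[
\partial_tw_1+u\cdot\nabla w_1-\px^2w_1+\px p=-w_1\px U_1-w_2\py U_1-U\cdot\nabla U_1
\]
with $h_k^{-1}\chi(y/2h_k)^2w_1$. The transport term reduces to a flux through $h_k<|y|<2h_k$. There $U=0$ and $|w_2|\le\int_{|y|<2h_k}|\px w_1|\,dy$. By \eqref{agmon}, the flux is at most
\[
Ch_k^{-3/2}\|w_1\|_{L^2(Q_{k-1})}^{3/2}\|\px w_1\|_{L^2(Q_{k-1})}^{3/2},
\]
and its time integral is at most $Ct^{1/4}E^{3/2}$. The pressure and $U\cdot\nabla U_1$ contribute $Ct^{1/2}E^{1/2}$, and $w_1\px U_1$ contributes $Ct^{1/2}E$. Summing \eqref{input} over the layers inside $Q_k$ shows that $w_2\py U_1$ contributes $Ct^{1/4+b}E^{1/2}$. Thus
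\[
E\lesssim t^{3/2}+t^{1/4+b}E^{1/2}+t^{1/2}E+t^{1/4}E^{3/2}.
\]
For small $T_0$, the bound on $E$ follows by continuity.
\end{proof}

\subsection{Crossing one layer}
By symmetry, $u_2=-\int_0^y\px u_1$. Integrating the equation for $u_1$ in $y$ therefore gives
\begin{equation}\label{eta}
w_2=\eta+\px H(u_1u_2),\qquad\eta:=e^{(t-\tau)\px^2}w_2(\tau)+\px^2H\int_0^y(u_1^2+p)\,dy' .
\end{equation}
We scale $\eta$ like $u_2$, and let $\eta_k\in Y$ be its value at $y=1$ in level-$k$ variables. In the same variables, its value at $y=2^{-\gamma}$ is $S\eta_{k+1}$. Put $\Theta(y)=\int_0^y\theta^2$.

\begin{lem}\label{cross}
Under the assumptions of Lemma \ref{local}, $\|\eta_{m+1}-\mu\eta_*\|_Y\lesssim\eps_{m+1}^2$, and for $k_0\le k\le m$,
\[
\|\eta_k-\cM\eta_{k+1}\|_Y+\|z_k-e^{\Theta\cT}S\eta_{k+1}\|_{L^2(I;Y)}\lesssim\eps_k^2 .
\]
\end{lem}
\begin{proof}
We use level-$k$ variables, in which $\eps^2=L^{-1}=\ell^{1/10}$. With norms taken over $0<y<1$, Lemma \ref{local} reads
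\begin{equation}\label{res}
\begin{gathered}
\|w_1(t)\|+\|\px w_1\|_{L^2(0,t;L^2)}\lesssim\eps\,t^{1/4+b},\\
\|p\|_{L^2(0,t;L^\infty_yL^2_x)}\lesssim\ell^{-1/2}t^{1/2},\qquad\sup_y|\px^2Hp|_t\lesssim\ell^{1/2}t .
\end{gathered}
\end{equation}
The first term of $\eta$ is independent of $y$ on the range we consider. So for $y\in I$,
\[
\eta(y)=S\eta_{k+1}+\px^2H\int_{2^{-\gamma}}^y\big(p+w_1^2+U_1^2+2U_1w_1\big)\,dy' .
\]
Call a contribution \emph{negligible} if it is $O(\eps^2)$ in $Y$, uniformly in $y$. By \eqref{heat}, this holds when the integrand has norm $O(\eps^2(1+t))$ in $L^2(0,t;L^1_yL^2_x)$.

\emph{Step 1: the terms $p$ and $w_1^2$.} The pressure is negligible by \eqref{res}. By \eqref{agmon} and \eqref{res}, $\|w_1^2\|_{L^2(0,t;L^1_yL^2_x)}\lesssim\eps^2t^{3/4+2b}$, so $w_1^2$ is negligible too. At level $m+1$ we have $U=0$ for $0<y<1$, and the first term of $\eta_{m+1}$ is $\mu\eta_*$. This proves the first assertion.

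The other two terms are supported in $y\in I$ and carry a factor $e^{-ct}$. In Steps 2--4 we therefore restrict to $y\in I$ and suppress powers of $1+t$.

\emph{Step 2: the term $U_1^2$.} Write
\[
U_1=\sum_{\omega}c_\omega e^{i\omega y},\qquad\ell^2\py U_1=\sum_\omega d_\omega e^{i\omega y},\qquad\omega\in\{\pm\omega_j\},
\]
where $c_{\omega_j}=\frac12\chi(j/L)f(t,x-j)\big(\theta+\theta'/(i\omega_j)\big)$, $c_{-\omega}=\overline{c_\omega}$ and $d_\omega=\ell^2(i\omega c_\omega+\py c_\omega)$. These coefficients and their $y$-derivatives are $O(e^{-ct})$ in $L^2_x\cap L^\infty_x$. There are $O(L^2)$ pairs $(\omega,\omega')$, and $|\omega+\omega'|\ge\ell^{-2}L^{-3}$ unless $\omega'=-\omega$. For such a nonresonant pair, and $Z$ vanishing at $y=\frac12$, integration by parts gives
\begin{equation}\label{ibp}
\Big|\int_{1/2}^ye^{i(\omega+\omega')y'}Z\,dy'\Big|\le2\ell^2L^3\int_I|\py Z|\,dy' .
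\end{equation}
So the nonresonant part of $U_1^2$ contributes $O(\ell^2L^5)$. The resonant part is $\frac12\theta^2g+O(\ell^4L^5)$, where $g=\sum_j\chi(j/L)^2|f(t,x-j)|^2$. The Fourier transform of $|f|^2$ is $O(e^{-ct})$ and supported in $|\xi|\le4$. There, Poisson summation gives
\[
\Big|\sum_j\chi(j/L)^2e^{-ij\xi}\Big|\lesssim L(1+L|\xi|)^{-3}.
\]
Hence $\|\px^2g(t)\|\lesssim L^{-3/2}e^{-ct}$, and $U_1^2$ is negligible.

\emph{Step 3: reduction of $U_1w_1$.} Put $B=w_1u_2=w_1U_2+w_1w_2$. The initial value of $w_1$ vanishes for $y\in I$, so \eqref{scaled} gives
\begin{gather*}
w_1=-\ell^2H(w_2\py U_1)-\ell^2\py HB+\mathcal R,\\
\mathcal R=H\big[\ell\,U_1\px w_1-\ell\,\px(u_1^2+p)-\ell^2\py(U_1U_2)\big].
\end{gather*}
By \eqref{heat}, \eqref{Uk} and \eqref{res}, $\mathcal R=O(\ell^{1/2})$ in $L^2_tL^1_yL^2_x$. So $U_1\mathcal R$ is negligible. Next,
\[
\ell^2\int_{1/2}^yU_1\py HB\,dy'=\ell^2U_1HB-\int_{1/2}^y\ell^2\py U_1\,HB\,dy' .
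\]
The last integral is negligible, because $\ell^2\py U_1=O(e^{-ct})$ and, by \eqref{heat}, \eqref{Uk}, \eqref{boot} and \eqref{res},
\[
\|HB(t)\|_{L^1_yL^2_x}\lesssim\ell^{4/5}\eps+\int_0^t(t-s)^{-1/4}\|w_1\|\|w_2\|\,ds\lesssim\eps^2 .
\]
To treat the boundary term, note that $|w_2|\le\ell^{-1}\|\px w_1\|_{L^2_y(0,1)}$. This implies $\|w_1w_2\|\lesssim\ell^{-1}\|w_1\|^{1/2}\|\px w_1\|^{3/2}$. With all powers of $t$ displayed, we get
\begin{equation}\label{B}
\|B\|_{L^1(0,t;L^2)}\lesssim\ell^{-1}\eps^2(1+t).
\end{equation}
Thus $\ell^2U_1HB$ is $O(\ell)$ in $L^2(I;Y)$, and it vanishes at $y=1$.

\emph{Step 4: the main term.} It remains to consider
\[
-2\ell^2U_1H(w_2\py U_1)=-2\sum_{\omega,\omega'}e^{i(\omega+\omega')y}\,c_\omega H(w_2d_{\omega'}).
\]
We have $\py w_2=-\ell^{-1}\px w_1$. By \eqref{ibp} and \eqref{res}, the nonresonant pairs contribute $O(\ell L^5)=O(\ell^{1/2})$. For $j\ne0$ we have $d_{\pm\omega_j}=O(L^{-2})$, so by \eqref{boot} these resonant pairs contribute $O(\eps/L)$ in total. Finally, $c_{\omega_0}=\frac12\theta f+O(\ell^2)$ and $d_{\omega_0}=\frac i2\theta f+O(\ell^2)$. Up to a negligible error, the two remaining pairs give
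\[
-\tfrac i2\theta^2\big[\bar fH(fw_2)-fH(\bar fw_2)\big]=\theta^2\big[FH(Gw_2)-GH(Fw_2)\big].
\]

\emph{Step 5: conclusion.} We have shown that
\[
\eta(y)=S\eta_{k+1}+\int_{1/2}^y\theta^2\,\cT z_k\,dy'+r(y),\qquad\|r\|_{L^2(I;Y)}+\|r(1)\|_Y\lesssim\eps^2 .
\]
In level-$k$ variables, \eqref{eta} reads $z_k=\eta+\ell\,\px H(U_1U_2+U_1w_2+B)$. The last term is $O(\eps^2)$ in $L^2(I;Y)$ by \eqref{heat}, \eqref{Uk}, \eqref{boot} and \eqref{B}. So $z_k$ solves a linear Volterra equation in $y$, up to an error $O(\eps^2)$. The solution without error is $e^{\Theta\cT}S\eta_{k+1}$. Gr\"onwall's lemma in $y$ gives the estimate for $z_k$. Setting $y=1$, where $\Theta=1$, gives the estimate for $\eta_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-non}]
Let $T_*=\min\{T,T_0\}$. Since $\varrho>q$, there are infinitely many $n\ge1$ with
\[
q^{-j}\|\cM^j\eta_*\|_Y\le q^{-n}\|\cM^n\eta_*\|_Y\qquad\text{for all }0\le j\le n .
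\]
For such a large $n$ and a small constant $\kappa>0$, put
\[
m+1=k_0+n,\qquad\mu_n=\frac{\kappa\eps_{k_0}}{\|\cM^n\eta_*\|_Y},\qquad\bar\eta_k=\mu_n\cM^{m+1-k}\eta_* .
\]
Before truncation in time, $\|\bar\eta_k\|_Y\le\kappa\eps_k$ for $k_0\le k\le m+1$, with equality for $k=k_0$.

Let $u^{n,\lambda}$ be the solution with $\mu=\lambda\mu_n$, where $0\le\lambda\le1$. Suppose that \eqref{boot} holds up to some $T'\le T_*$. Since $\spr\cM<q^2$, Lemma \ref{cross} yields
\[
\|\eta_k-\lambda\bar\eta_k\|_Y\lesssim\sum_{j\ge k}\|\cM^{j-k}\|\,\eps_j^2\lesssim\eps_k^2,
\]
and hence
\begin{equation}\label{close}
\|z_k-\lambda e^{(\Theta-1)\cT}\bar\eta_k\|_{L^2(I;Y)}\le C\eps_k^2 .
\end{equation}
In particular, $\|z_k\|_{L^2(I;Y)}\le C\kappa\eps_k+C\eps_k^2$. We fix $\kappa$ small and then take $k_0$ large, so that this is at most $\eps_k/2$. The finitely many norms in \eqref{boot} are continuous in $T'$ and vanish at $T'=\tau$. So \eqref{boot} and \eqref{close} hold with $T'=T_*$.

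We next check that the truncation at $T_*$ does not remove the signal. By compactness, there is $R$ with $\|\mathbf 1_{t>R}(\cM-S)\|\le1/4$. As $\bar\eta_{k_0}=\cM\bar\eta_{k_0+1}$ and $\|S\|\le1/4$, this gives
\[
\|\mathbf 1_{t<R}\,\bar\eta_{k_0}\|_Y\ge\kappa\eps_{k_0}/2 .
\]
Take $k_0$ so large that $Rt_{k_0}\le T_*$. Write $N(u)=\|z_{k_0}\|_{L^2(I;Y)}$, computed up to time $T_*$. The operators $e^{(\Theta-1)\cT}$ have uniformly bounded causal inverses. So \eqref{close} gives
\[
N(u^{n,0})\le a_0:=C\eps_{k_0}^2,\qquad N(u^{n,1})\ge a_1:=c\kappa\eps_{k_0}-C\eps_{k_0}^2 .
\]
We fix $k_0$, independently of $n$, so large that $a_0<a_1$.

Let $a\in(a_0,a_1)$. Smooth solutions depend continuously on $\lambda$, so $N(u^{n,\lambda_n})=a$ for some $\lambda_n$. As $n\to\infty$, the starting times $\tau$ tend to zero. The data $u^{n,\lambda_n}(\tau)$ are bounded in $L^\infty$ and converge to $u_0$ in $L^2$. Apply Proposition \ref{compact} to $u^{n,\lambda_n}(\tau+\cdot)$. A subsequence converges in $L^2(0,T;L^2)$ to a weak solution $u^a$ with $u^a(0)=u_0$. The quantity $N$ is a weighted $L^2$ norm of $u_2-U_2^{k_0}$ on one fixed layer, so $N(u^a)=a$. Different values of $a$ therefore give different solutions.
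\end{proof}

\appendix
\section{Auxiliary analytic results}
\begin{lem}[Products]\label{product}
For $1/2<\sigma<1$ and functions on $\R$,
\[
\|fg\|_{H^{1/2}}\lesssim\|f\|_{H^\sigma}\|g\|_{H^{1/2}},\qquad\|fg\|_{H^{1-\sigma}}\lesssim\|f\|_{H^{1/2}}\|g\|_{H^{1/2}}.
\]
\end{lem}
\begin{proof}
These follow from the paraproduct estimates in \cite[Section 2.8]{BCD}.
\end{proof}

\begin{lem}[Spectral radius]\label{spectral}
Consider bounded operators on a complex Hilbert space.
\begin{enumerate}
\item[(i)] Let $A(z)$ be entire, with $\log\spr A(z)\le C(1+|z|)^{2/3}$. If $\spr A(z)\le\varrho$ for all real $z$, then the same holds for all complex $z$.
\item[(ii)] Let $\|S\|<1$ and let $K$ be compact. Every spectral value of $S+K$ of modulus at least $1$ is an isolated eigenvalue of finite multiplicity, both of $S+K$ and of its transpose. The number $\max\{1,\spr(S+K)\}$ is norm-continuous in $K$.
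\end{enumerate}
\end{lem}
\begin{proof}
The function $\log\spr A(z)$ is subharmonic by Vesentini's theorem \cite{Ve}. So (i) is the Phragm\'en--Lindel\"of principle in the two half-planes \cite[Section 2.3]{Ra}. For (ii), see \cite[Chapter IV, \S\S3 and 5]{Ka}.
\end{proof}

\end{document}
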